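# Similarity of samples in any dimension: a central limit theorem for optimal partial matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two samples of size $n$ in $\mathbb R^d$ are trimmed by a fraction $\alpha$ so as to minimize the Wasserstein distance between the remaining parts. We obtain the limit theory of this statistic when $\alpha$ exceeds the total variation distance between the generators. The distance has exact order $n^{-1/d}$, the trimmed samples converge to one distinguished common trimming, and the fluctuations are Gaussian with positive variance. This holds in every dimension, for every exponent $p\ge1$ and for arbitrary densities. The proof rests on a decay of correlations for optimal partial matchings of Poisson processes, valid at all intensities.

## 1. Over-fitting vs. dimension

A comparison of two populations must often tolerate a minority of individuals who follow a different pattern. Álvarez-Esteban, del Barrio, Cuesta-Albertos and Matrán [2] call two laws $P$ and $Q$ *$\alpha$-similar* if both are mixtures that give weight at least $1-\alpha$ to one common law. This is equivalent to $d_{\rm TV}(P,Q)\le\alpha$. To assess similarity, they discard a fraction of each sample, chosen to bring the remaining parts as close as possible in Wasserstein distance. For samples of equal size this is a problem of *optimal partial matching*.

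Their method relies on an over-fitting effect. On the line, and under smoothness assumptions, trimming beyond $d_{\rm TV}(P,Q)$ makes the distance $o_P(n^{-1/2})$. This upper bound does not give the distribution of the statistic, and the test in [2] is calibrated against untrimmed bootstrap samples. Nor does it say what the trimmed samples estimate, since in this regime $P$ and $Q$ have many common trimmings.

We answer both questions in all dimensions. Let $P$ and $Q$ have any densities on $\mathbb R^d$, let $d_{\rm TV}(P,Q)<\alpha<1$, and let $S_n$ be $n^{p/d}$ times the $p$th power of the trimmed distance. We prove that
$$
S_n\to c_\alpha\in(0,\infty)\quad\text{a.s.},\qquad 
\sqrt n\,\big(S_n-\operatorname{med}S_n\big)\to_w N(0,\sigma_\alpha^2),\quad \sigma_\alpha>0,
$$
and we identify the limit of the trimmed samples. No assumption is made on smoothness, moments or supports. In particular, a fixed trimming level above $\alpha_0$ gives asymptotic normality throughout the hypothesis of $\alpha_0$-similarity, including its boundary and the case $P=Q$.

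The difficulty is that one new observation can rearrange the optimal matching along an arbitrarily long alternating path. For $d\ge2$ and light trimming, the graph of admissible pairs percolates, so the problem does not split into finite clusters. We show that distant observations nevertheless have vanishing influence. This is Theorem 1 in Section 2. Section 3 contains the limit theorems, and the longer proofs are collected in an Appendix.

Throughout, $d\ge1$ and $p\ge1$ are fixed. We write $B(x,L)$ for the open Euclidean ball, $B_L=B(0,L)$, and $|\cdot|$ for norm, volume or cardinality. Weak convergence is denoted by $\to_w$ and $\mathcal W_p$ is the Wasserstein distance of order $p$. The constants $c,C>0$ may change from line to line.

## 2. Trimming and matching

### 2.1. Trimmings of two samples

The set of $\alpha$-trimmings of $P$ is $\mathcal R_\alpha(P)=\{R\text{ probability}:R\le P/(1-\alpha)\}$. Let $P_n,Q_n$ be the empirical measures of independent i.i.d. samples $X_1,\dots,X_n$ from $P$ and $Y_1,\dots,Y_n$ from $Q$. Our statistic is
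$$
S_n=S_n(\alpha)=n^{p/d}\min\big\{\mathcal W_p^p(R,R'):R\in\mathcal R_\alpha(P_n),\ R'\in\mathcal R_\alpha(Q_n)\big\},
$$
and $(P_{n,\alpha},Q_{n,\alpha})$ denotes any minimizer.

Put $k=n(1-\alpha)$ and $c_{ij}=n^{p/d}|X_i-Y_j|^p$. Then $kS_n$ is the minimum of $\sum\pi_{ij}c_{ij}$ over nonnegative matrices with total mass $k$ and with row and column sums at most one. We remove the constraint on the mass with a multiplier.

**Definition 1.** A *configuration* $G$ is a locally finite family of red and blue points in $\mathbb R^d$. Given $t>0$, a red point $x$ and a blue point $y$ form a pair of weight
$$
w(x,y)=(t-|x-y|^p)_+ .
$$
The weight is positive at distances less than the *range* $r=t^{1/p}$. A *matching* is a set of disjoint pairs of positive weight. If $G$ has finitely many pairs of positive weight, $F_t(G)$ is the largest total weight of a matching. The *values* of a new red point at $x$ and of a new blue point at $y$ are
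$$
v_t(x;G)=F_t(G+x)-F_t(G),\qquad u_t(y;G)=F_t(G+y)-F_t(G).
$$

Both values lie in $[0,t]$. We set $F_0=0$ and omit $t$ when it is fixed.

Let $G_n$ have red points $n^{1/d}X_i$ and blue points $n^{1/d}Y_i$. Linear programming duality and the integrality of the bipartite matching polytope give
$$
kS_n=\max_{t\ge0}\{tk-F_t(G_n)\}. \tag{1}
$$
If $\hat t$ attains this maximum, every optimal $\pi$ satisfies $\sum\pi_{ij}(\hat t-c_{ij})=F_{\hat t}(G_n)$.

Part (a) of the next lemma is due to Shapley [23].

**Lemma 1.** (a) *In any finite bipartite graph with nonnegative weights, the value of a vertex does not increase when a vertex of its own colour is added. It does not decrease when a vertex of the other colour is added.*

(b) *For finite $G$, the functions $t\mapsto v_t(x;G)$ and $t\mapsto u_t(y;G)$ are nondecreasing and $1$-Lipschitz.*

*Proof.* The symmetric difference of two matchings consists of alternating paths and cycles. Exchanging the matchings on one component preserves their combined weight.

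Let $x,x'$ be new red vertices, and take optimal matchings of $G+x+x'$ and $G$. An alternating path from $x$ to $x'$ would have an odd number of edges, which is impossible for ends of equal colour. Exchanging on the component of $x'$ gives
$$F(G+x+x')+F(G)\le F(G+x)+F(G+x').$$
Now let $y$ be a new blue vertex, and take optimal matchings of $G+x$ and $G+y$. An alternating path from $x$ to $y$ would have an even number of edges, which is again impossible. Exchanging on the component of $x$ gives
$$F(G+x)+F(G+y)\le F(G+x+y)+F(G).$$
This proves (a).

Except at finitely many $t$, the derivative of $F_t$ is the size of any optimal matching. Take optimal matchings of $G$ and $G+x$ and exchange them on the component of $x$. This turns the first into an optimal matching of $G+x$, and increases its size by $0$ or $1$. Part (b) follows. ∎

### 2.2. Related concepts and works

The multiplier in (1) is standard in optimal partial transport; see Caffarelli and McCann [7]. The closest result on the random problem is that of del Barrio and Matrán [11]. They proved that the trimmed distance is $O_P(n^{-1/d})$ for the uniform law on a cube, without a limiting constant or distribution. Finite-sample certificates of dissimilarity, based on trimmed kernel discrepancies, are studied in [17].

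For complete matchings the size of the cost has been studied extensively; see [1, 3, 4]. The central limit theorem of del Barrio and Loubes [10] has zero variance when $P=Q$, and limit laws in that case are posed as an open problem in [9]. Feng and Mordant [13] and Feng [12] recently treated the quadratic cost between a uniform sample on the torus and the uniform measure. In dimensions two and three their limits are not Gaussian. These results do not cover trimming, two samples or general densities.

More is known when the edge weights are independent. Wästlund [24] proved decay of boundary influence for the diluted mean-field matching problem, and Cao [8] proved a central limit theorem for it; see also [18, 21]. Krishnan and Ray [20] proved uniqueness of the limiting ground state, and a central limit theorem, for the disordered monomer–dimer model on $\mathbb Z^d$. Those results are the closest analogues of Theorems 1 and 3. Their arguments use the freedom to vary one weight while fixing the others. In the Euclidean model, moving a point changes all its weights together.

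Step 1 of our proof counts disagreement paths against the boundary of a ball, a classical device going back at least to Burton and Keane [6]. The new ingredient is the movable source of points in Steps 2 and 3. The passage from decay of influence to normality follows the martingale method of Kesten and Lee [19] and Penrose and Yukich [22].

### 2.3. The screening effect of trimming

Let $\Lambda$ be a bounded set. Write $G^+_\Lambda$ for $G$ with the red points outside $\Lambda$ deleted, and $G^-_\Lambda$ for $G$ with the blue points outside $\Lambda$ deleted. Each has finitely many pairs of positive weight.

Let $x\in\Lambda$. By Lemma 1, $v(x;G_\Lambda^+)$ decreases and $v(x;G^-_\Lambda)$ increases as $\Lambda$ grows. Both depend only on the points within distance $r$ of $\Lambda$. If a finite configuration $G'$ has the same points as $G$ in that region, then
$$
v(x;G_\Lambda^-)\le v(x;G')\le v(x;G^+_\Lambda). \tag{2}
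$$
These are therefore extreme boundary conditions. The same statements hold for $u$, with the signs exchanged.

We call $G$ *Poisson$(a,b)$* if its red and blue points are independent Poisson processes on $\mathbb R^d$ with intensities $a$ and $b$.

**Theorem 1.** *Let $a,b,t>0$ and let $G$ be Poisson$(a,b)$. There is $C=C(d,p,t,a,b)$ such that*
$$
E\big[v(0;G^+_{B_L})-v(0;G^-_{B_L})\big]\le C\,\frac{\log L}{L},\qquad L\ge2 .
$$

Hence the two bounds in (2) have a common almost sure limit as $\Lambda\uparrow\mathbb R^d$. We denote it by $v(x;G)$, and define $u(y;G)$ in the same way. Put
$$\bar v_t(a,b)=Ev_t(0;G),\qquad \bar u_t(a,b)=Eu_t(0;G).$$

Call a matching of an infinite configuration *locally optimal* if no change of finitely many pairs increases its weight.

**Corollary 1.** *Let $d\ge2$ and $a,b,t>0$. Almost surely, a Poisson$(a,b)$ configuration has exactly one locally optimal matching.*

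For perfect matchings the analogous questions are delicate [15]. For instance, no stationary locally optimal perfect matching exists in the plane for the quadratic cost [16].

The limit constants in Section 3 are built from the following function.

**Proposition 1.** *For $G$ Poisson$(a,b)$, the limit*
$$
\psi(t;a,b)=\lim_{L\to\infty}L^{-d}\,EF_t\big(G\cap[0,L]^d\big)
$$
*exists. It is zero if $ab=0$. If $ab>0$, then $\partial_a\psi=\bar v_t$ and $\partial_b\psi=\bar u_t$. In that case $\psi$ is continuously differentiable and strictly convex in $t>0$, and $\partial_t\psi$ increases from $0$ to $a\wedge b$.*

## 3. The limit law of the trimmed distance

Let $P$ and $Q$ have densities $f$ and $g$. Write $\delta=d_{\rm TV}(P,Q)=1-\int f\wedge g$, and fix $\alpha\in(\delta,1)$. Define
$$
\Psi(t)=\int_{\mathbb R^d}\psi\big(t;f(x),g(x)\big)\,dx .
$$
By Proposition 1 and dominated convergence, $\Psi'$ is continuous and strictly increasing from $0$ to $1-\delta$. So there is a unique $t_\alpha>0$ with $\Psi'(t_\alpha)=1-\alpha$. Set
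$$
c_\alpha=t_\alpha-\frac{\Psi(t_\alpha)}{1-\alpha}>0,\qquad
P_\alpha(dx)=\frac{\partial_t\psi\big(t_\alpha;f(x),g(x)\big)}{1-\alpha}\,dx .
$$

**Theorem 2.** *Almost surely, $S_n\to c_\alpha$, $P_{n,\alpha}\to_wP_\alpha$ and $Q_{n,\alpha}\to_wP_\alpha$.*

Since $\partial_t\psi\le f\wedge g$, the law $P_\alpha$ belongs to $\mathcal R_\alpha(P)\cap\mathcal R_\alpha(Q)$. Theorem 2 says which element of this set the procedure selects. The same inequality compares $P_\alpha$ with the canonical common core $P_0$ of [2], whose density is $(f\wedge g)/(1-\delta)$:
$$d_{\rm TV}(P_\alpha,P_0)\le\frac{\alpha-\delta}{1-\delta}.$$

To describe the variance, take $t=t_\alpha$. Give the points of a Poisson$(a,b)$ configuration $G$ independent uniform marks in $[0,1]$. Let $V_s$ and $U_s$ be the conditional expectations of $v(0;G)$ and $u(0;G)$ given the points with mark at most $s$. Put
$$
\gamma(a,b)=\int_0^1\big(a\,EV_s^2+b\,EU_s^2\big)\,ds .
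$$
When $ab=0$ we take $\gamma,\bar v,\bar u,V_s,U_s$ to be zero. Our main result is the following.

**Theorem 3.** *Let $f,g$ be any probability densities on $\mathbb R^d$, let $d_{\rm TV}(P,Q)<\alpha<1$, and let $m_n$ be a median of $S_n$. Then*
$$
\sqrt n\,(S_n-m_n)\to_wN(0,\sigma_\alpha^2),
$$
*where*
$$
(1-\alpha)^2\sigma_\alpha^2=\int\gamma(f,g)-\Big(\int f\,\bar v(f,g)\Big)^2-\Big(\int g\,\bar u(f,g)\Big)^2>0 .
$$
*If $P$ and $Q$ have finite moments of order $2p$, then $m_n$ can be replaced by $ES_n$.*

*The limit with median centering, and Theorem 2, remain valid if the samples of size $n$ are drawn from densities $f_n\to f$ and $g_n\to g$ in $L^1$ and trimmed at levels $\alpha_n\to\alpha$.*

The last assertion has two consequences, both by the usual subsequence arguments. First, the normal approximation is uniform over every $L^1$-compact family of pairs $(f,g)$ with $d_{\rm TV}<\alpha$. Second, resampling from any $L^1$-consistent density estimates consistently estimates the law of $\sqrt n(S_n-m_n)$.

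It was suggested in [2] that the sharp change in behaviour at $\alpha=\delta$ could be used to estimate the similarity level. Theorem 2 justifies this in every dimension.

**Corollary 2.** *Let $A_n\to\infty$ with $A_n=o(n^{p/d})$, and put $\hat\delta_n=\inf\{\alpha\in[0,1):S_n(\alpha)\le A_n\}$, with $\inf\emptyset=1$. For any two densities, $\hat\delta_n\to d_{\rm TV}(P,Q)$ almost surely.*

*Proof.* The function $S_n(\cdot)$ is nonincreasing, and $S_n(\alpha)$ stays bounded for $\alpha>\delta$. Suppose that $n^{-p/d}S_n(\alpha)\to0$ along a subsequence. The trimmed measures are dominated by $P_n/(1-\alpha)$ and $Q_n/(1-\alpha)$, so they are tight. They then have a common limit point in $\mathcal R_\alpha(P)\cap\mathcal R_\alpha(Q)$, which forces $\alpha\ge\delta$. ∎

**Remark 1.** Our results concern samples of equal size, and they do not cover trimming levels that converge to $\delta$. We do not claim that $m_n$ can be replaced by $c_\alpha$ in Theorem 3.

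## Appendix

We use the Mecke formula [14, Chapter 4]. For a Poisson process $\eta$ of intensity $b$ and $h\ge0$, it states that
$$
E\sum_{y_1,\dots,y_j\in\eta\ {\rm distinct}}h\big(y_1,\dots,y_j;\eta\setminus\{y_1,\dots,y_j\}\big)=b^j\int Eh(y_1,\dots,y_j;\eta)\,dy_1\cdots dy_j .
$$

### A.1. Proof of Theorem 1

The difference to be bounded is at most $t$, so we may take $L$ large.

If $d=1$, then with probability at least $1-Ce^{-cL}$ both $(-L,0)$ and $(0,L)$ contain an empty interval of length $r$. No pair of positive weight crosses such an interval, so the two values coincide. From now on $d\ge2$.

Almost surely, distinct finite matchings have distinct weights. Indeed, some blue point $y$ is treated differently by the two. As a function of its position, the difference of the weights is a constant plus either $\pm|y-z|^p$ or $|y-z|^p-|y-z'|^p$, with $z\ne z'$. These functions are real analytic and nonconstant on the connected set $\mathbb R^d\setminus\{z,z'\}$, so their level sets are null. The same holds if red copies of a fixed point $x$ are added, provided that we do not distinguish between the copies.

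For $x\in\Lambda$ define the set of configurations
$$
\mathcal E(x,\Lambda)=\big\{G:\ v(x;G^+_\Lambda)>0,\ \ v(x;G^-_\Lambda)=0\big\}.
$$
It shrinks as $\Lambda$ grows. By stationarity, $q(L)=\mathbb P\big(G\in\mathcal E(x,B(x,L))\big)$ does not depend on $x$.

**Step 1. We show that $q(L)\le C/L$.**

Take $\Lambda=B_{L/2}$, and let $M^\pm$ be the unique optimal matching of $G^\pm_\Lambda$. Consider a red point $x$ of $G$ in $\Lambda$ such that $G-x\in\mathcal E(x,B(x,L))$. Since $\Lambda\subset B(x,L)$, we have $G-x\in\mathcal E(x,\Lambda)$. Thus $x$ is covered by $M^+$ and not by $M^-$, so it is an end of a path in $M^+\triangle M^-$.

This path must leave $\Lambda$. Otherwise, exchanging $M^+$ and $M^-$ along it would give new matchings of $G^+_\Lambda$ and $G^-_\Lambda$ with the same combined weight. Both would be optimal, contrary to uniqueness.

Every pair in $M^\pm$ has a point in $\Lambda$. Hence the path contains a point of $B_{L/2+r}\setminus B_{L/2}$. The paths are disjoint and have two ends each, so the Mecke formula gives
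$$
a\,|B_{L/2}|\,q(L)\le2(a+b)\,|B_{L/2+r}\setminus B_{L/2}| .
$$
This proves the claim.

**Step 2. A source of red points.**

Now take $\Lambda=B_L$ with $L\ge2r$, and write $G^\pm=G^\pm_\Lambda$. Fix $x$ with $|x|\le L/2$. Let $N(x)$ be the set of blue points in $B(x,r)$; it is contained in $\Lambda$. For $T\subset N(x)$ put
$$
\varphi^\pm(T)=\sum_{y\in T}w(x,y)+F(G^\pm-T)-F(G^\pm),\qquad H^\pm(x)=\max_{T\subset N(x)}\varphi^\pm(T).
$$
Thus $H^\pm(x)$ is the gain from placing an unlimited number of red points at $x$. Almost surely the maximizer $T^\pm$ is unique. It is the set of blue points served by this source. We claim that
$$
T^-\subset T^+,\qquad E\,|T^+\setminus T^-|\le e^{b|B_r|}\,q(L/2). \tag{3}
$$

To prove the inclusion, fix $y\in N(x)$. Give every other $y'\in N(x)$ a new red neighbour, joined only to $y'$, with weight $w(x,y')$. In the resulting graph, the value of such a private neighbour for $y$ is
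$$
\max_T\varphi^\pm(T)-\max_{T\not\ni y}\varphi^\pm(T).
$$
It is positive exactly when $y\in T^\pm$. We pass from $G^-$ to $G^+$ by deleting red points and adding blue points. By Lemma 1(a), this cannot decrease the value of a red vertex. Hence $T^-\subset T^+$.

For the second assertion, observe that for $y\in N(x)\setminus T$,
$$
\varphi^\pm(T\cup\{y\})-\varphi^\pm(T)=w(x,y)-u(y;G^\pm-T-y). \tag{4}
$$
By Lemma 1(a), this increment does not increase as $T$ grows. Considering the possible partners of a single red point at $x$, we also have
$$
v(x;G^\pm-T)=\max\Big\{0,\ \max_{y\in N(x)\setminus T}\big[\varphi^\pm(T\cup\{y\})-\varphi^\pm(T)\big]\Big\}. \tag{5}
$$

Let $y\in T^+\setminus T^-$ and $T=T^+\setminus\{y\}$. Since $T^+$ is the unique maximizer of $\varphi^+$, (5) gives $v(x;G^+-T)>0$. The increments (4) of $\varphi^-$ are nonpositive at $T^-$, and therefore also at $T\supset T^-$. So $v(x;G^--T)=0$. Consequently
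$$
G-T\in\mathcal E(x,\Lambda)\subset\mathcal E\big(x,B(x,L/2)\big).
$$
Different points $y$ give different sets $T$. The Mecke formula now yields
$$
E|T^+\setminus T^-|\le E\sum_{T\subset N(x)}\mathbf 1\big\{G-T\in\mathcal E(x,B(x,L/2))\big\}
=\sum_{j\ge0}\frac{(b|B_r|)^j}{j!}\,q(L/2).
$$
This proves (3).

**Step 3. Moving the source.**

Put $D=H^+-H^-$. Add red points at $x$ one at a time. For $j=\max(1,|N(x)|)$ we get
$$
H^\pm(x)=\sum_{i=0}^{j-1}v\big(x;G^\pm+i\text{ red copies of }x\big).
$$
By Lemma 1(a), each term with sign $+$ is at least the corresponding term with sign $-$. Keeping only $i=0$,
$$
v(0;G^+)-v(0;G^-)\le D(0). \tag{6}
$$

In the definition of $H^\pm(x)$ we may let $T$ range over all sets of blue points in $\Lambda$, since points with $w(x,y)=0$ cannot improve the maximum. So $H^\pm$ is a maximum of finitely many Lipschitz functions, and $D$ is Lipschitz.

Fix a unit vector $e$ and $s\in(0,L/2)$. Almost surely, the maximizers at $se$ are unique and no blue point is at distance $0$ or $r$ from $se$. The maximizers are then constant near $se$, and
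$$
\frac{d}{ds}D(se)=\sum_{y\in T^+\setminus T^-}\frac d{ds}w(se,y).
$$
The function $w(\cdot,y)$ has Lipschitz constant $pr^{p-1}$. By (3) and Step 1,
$$
E\Big|\frac d{ds}D(se)\Big|\le \frac CL . \tag{7}
$$

If $N(se)$ is empty, then $D(se)=0$. Considering disjoint balls of radius $r$ along the ray, we see that this happens for some $s\in[0,\ell]$ with probability at least $1-Ce^{-c\ell}$. On that event, $D(0)\le\int_0^\ell|\frac d{ds}D(se)|\,ds$. For $\ell\le L/2$, (6), (7) and Fubini's theorem give
$$
E\big[v(0;G^+)-v(0;G^-)\big]\le Ce^{-c\ell}+\frac{C\ell}{L} .
$$
Taking $\ell=c^{-1}\log L$ completes the proof. ∎

*Proof of Corollary 1.* Each point has finitely many possible partners. So the optimal matchings of $G\cap B_L$ converge pair by pair along a subsequence, and the limit is locally optimal.

Let $M$ be any locally optimal matching. Let $G'$ consist of the points of $G$ in $B_L$ together with their partners in $M$. The restriction of $M$ is optimal for $G'$. A red point $x\in B_L$ therefore chooses a largest number among
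$$
0\quad\text{(no partner)},\qquad w(x,y)-u(y;G'-x-y)\quad\text{(partner }y\in N(x)).
$$
By (2), Theorem 1 and the Mecke formula, almost surely these numbers converge, as $L\to\infty$, to $0$ and $w(x,y)-u(y;G-x-y)$. The limits do not depend on $M$.

The limits are also almost surely distinct. Indeed, by the Mecke formula we may fix $G-x$ and vary $x$, and ties then occur on the null level sets considered above. So the partner of every red point is determined by $G$. ∎

### A.2. First-order asymptotics

*Proof of Proposition 1.* Let $K=[0,L]^d$ and $a,b>0$. Differentiating the Poisson weights gives
$$
\partial_aEF(G\cap K)=\int_KEv(x;G\cap K)\,dx .
$$
By (2) and Theorem 1, the right side divided by $L^d$ tends to $\bar v(a,b)$. It is bounded by $t$, and $F$ vanishes when $ab=0$. Hence $\psi$ exists and
$$
\psi(t;a,b)=\int_0^a\bar v(a',b)\,da'=\int_0^b\bar u(a,b')\,db',
$$
where the second formula follows by symmetry. In particular, $\psi$ is $t$-Lipschitz in each of $a$ and $b$.

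The functions $(a,b)\mapsto Ev(0;G^\pm_{B_L})$ are continuous. They converge to $\bar v$ from above and from below, so $\bar v$ is continuous on $(0,\infty)^2$. The same holds for $\bar u$. Thus $\psi$ is continuously differentiable in $(a,b)$. Differentiability in $t$ follows from the scaling identity
$$
\psi(t;a,b)=t^{1-d/p}\,\psi\big(1;t^{d/p}a,t^{d/p}b\big).
$$

The function $F_t$ is convex in $t$, and its slope is at most the number of points of either colour. So $\psi$ is convex with slope in $[0,a\wedge b]$.

For strict convexity, fix $0<t_1<t_2$. For $t\le t_2$, $F_t$ is a sum of convex functions, one for each connected component of the graph with range $t_2^{1/p}$. An isolated pair with $|x-y|^p\in(t_1,t_2)$ contributes a positive amount to
$$F_{t_1}+F_{t_2}-2F_{(t_1+t_2)/2}.$$
Such pairs have positive intensity, so the corresponding expression for $\psi$ is positive.

Finally, $\psi\le t\,ab|B_r|$, so the slope at zero vanishes. Matching separately inside cubes of side $\ell$ gives
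$$
\psi(t;a,b)\ge\big(t-(\sqrt d\,\ell)^p\big)\,\ell^{-d}\,E(N\wedge N'),
$$
where $N,N'$ are independent Poisson variables with means $a\ell^d$ and $b\ell^d$. Divide by $t$, let $t\to\infty$ and then $\ell\to\infty$. The slope at infinity is $a\wedge b$. ∎

From now on the samples have densities $f_n\to f$ and $g_n\to g$ in $L^1$, and $k=n(1-\alpha_n)$ with $\alpha_n\to\alpha$.

Let $A$ be a dyadic cube. Define $F_{t,t'}(G_n)$ like $F_t(G_n)$, but with $t'$ in place of $t$ for the pairs whose red point lies in $n^{1/d}A$.

**Lemma 2.** *For $t,t',\varepsilon>0$ there are $c,C>0$ such that*
$$
\mathbb P\Big(\Big|\frac{F_{t,t'}(G_n)}n-\int_{A^c}\psi(t;f,g)-\int_A\psi(t';f,g)\Big|>\varepsilon\Big)\le Ce^{-cn}.
$$

*Proof.* Adding, deleting or replacing one point changes $F_{t,t'}$ by at most $\tau=t\vee t'$. By the bounded differences inequality [5, Theorem 6.2], it suffices to prove convergence of the mean.

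Replacing the two sample sizes by independent Poisson variables with mean $n$ changes the mean of $F_{t,t'}$ by $O(\sqrt n)$. Next approximate $f,g$ in $L^1$ by nonnegative functions $\tilde f,\tilde g$ that are constant on the cubes of a dyadic grid compatible with $A$ and vanish outside finitely many of them. Coupling the Poisson processes, we change the mean by at most
$$\tau n\big(\|f_n-\tilde f\|_1+\|g_n-\tilde g\|_1\big).$$
The integrals in the statement change by at most $\tau(\|f-\tilde f\|_1+\|g-\tilde g\|_1)$.

For the step functions, forbid the pairs that join different cubes. Only points within distance $\tau^{1/p}$ of the rescaled faces are affected, so the mean changes by $O(n^{1-1/d})$. The definition of $\psi$ now applies in each cube. ∎

*Proof of Theorem 2.* The function $t\mapsto(tk-F_t(G_n))/n$ is concave. Its limit $t(1-\alpha)-\Psi(t)$ has the unique maximizer $t_\alpha$. Apply Lemma 2 at $t_\alpha$ and $t_\alpha\pm\varepsilon$, for $0<\varepsilon<t_\alpha$. We obtain
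$$
\mathbb P\big(\text{some maximizer }\hat t\text{ in (1) satisfies }|\hat t-t_\alpha|>\varepsilon\big)\le Ce^{-cn}. \tag{8}
$$

The functions $F_{t,t'}(G_n)/n$ are $1$-Lipschitz in each parameter. By the Borel–Cantelli lemma, the convergence in Lemma 2 is therefore almost sure and locally uniform in $(t,t')$. Also $\hat t\to t_\alpha$ almost surely. Hence $S_n\to c_\alpha$.

An optimal $\pi$ gives mass $kP_{n,\alpha_n}(A)$ to the pairs with $X_i\in A$. It lies in the matching polytope, so for small $\varepsilon$ of either sign
$$
F_{\hat t,\hat t+\varepsilon}(G_n)\ge F_{\hat t}(G_n)+\varepsilon\,k\,P_{n,\alpha_n}(A).
$$
Divide by $n$, let $n\to\infty$, and then let $\varepsilon\to0$ from each side. Since $\psi$ is differentiable in $t$, we get $P_{n,\alpha_n}(A)\to P_\alpha(A)$.

Almost surely this holds for all dyadic cubes. As $P_\alpha$ is a probability, weak convergence follows. The argument for $Q_{n,\alpha_n}$ is symmetric. ∎

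### A.3. Asymptotic theory for the fluctuations

We first treat a fixed multiplier. Write $\Sigma^2=(1-\alpha)^2\sigma_\alpha^2$.

**Proposition 2.** *For $t=t_\alpha$ we have $\Sigma^2>0$ and*
$$n^{-1/2}\big(F_t(G_n)-EF_t(G_n)\big)\to_wN(0,\Sigma^2).$$

*Proof.* Reveal the observations in the order $X_1,Y_1,X_2,Y_2,\dots$. Let $(\mathcal G_j)$ be the resulting filtration, and let $\xi_1,\dots,\xi_{2n}$ be the martingale differences of $F(G_n)$. They are bounded by $t$. By the martingale central limit theorem [25, Corollary 3.1], it suffices to show that
$$
\frac1n\sum_{j=1}^{2n}E(\xi_j^2\mid\mathcal G_{j-1})\to\Sigma^2\quad\text{in probability.} \tag{9}
$$

Let $G_n^{(i)}$ be $G_n$ without its $i$th red point, and put
$$
V_{n,i}(x)=E\big[v(n^{1/d}x;G_n^{(i)})\,\big|\,\mathcal G_{2i-2}\big].
$$
We have $F(G_n)=F(G_n^{(i)})+v(n^{1/d}X_i;G_n^{(i)})$, and $X_i$ is independent of $G_n^{(i)}$. Therefore $\xi_{2i-1}=V_{n,i}(X_i)-\int V_{n,i}f_n$, and
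$$
E(\xi_{2i-1}^2\mid\mathcal G_{2i-2})=\int V_{n,i}^2f_n-\Big(\int V_{n,i}f_n\Big)^2 . \tag{10}
$$

Fix $s\in(0,1)$ and let $i=\lceil sn\rceil$. Write $V_s^x$ for the variable $V_s$ at intensities $(f(x),g(x))$. We claim that
$$
\int V_{n,i}^{\,j}\,f_n\to\int E\big[(V_s^x)^j\big]f(x)\,dx\quad\text{in probability},\qquad j=1,2. \tag{11}
$$
Since $V_{n,i}$ is bounded, we may replace $f_n$ by $f$ on the left. It is enough to prove (11) along a further subsequence of an arbitrary subsequence.

For each integer $R$, continuity of translations in $L^1$ shows that
$$
x\mapsto\int_{B_R}\Big(|f_n(x+n^{-1/d}z)-f(x)|+|g_n(x+n^{-1/d}z)-g(x)|\Big)\,dz
$$
tends to zero in $L^1(\mathbb R^d)$. Pass to a subsequence along which it tends to zero almost everywhere, for all $R$. Take two distinct points $x,x'$ of convergence, with $f(x),f(x')>0$.

Consider the parts of $G_n^{(i)}$ in $B(n^{1/d}x,R)$ and $B(n^{1/d}x',R)$. Recentre them, and split each into its revealed and unrevealed points. By the Poisson approximation to the binomial, these four configurations converge jointly in total variation to independent Poisson configurations on $B_R$. At $x$ the intensities are $s(f(x),g(x))$ and $(1-s)(f(x),g(x))$, and similarly at $x'$.

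Apply (2) with $\Lambda=B(n^{1/d}x,L)$, and take conditional expectations. This gives
$$V^-_{n,L}(x)\le V_{n,i}(x)\le V^+_{n,L}(x).$$
For $R>L+r$, each bound is a function of the revealed points in $B(n^{1/d}x,R)$. The unrevealed points are independent of these and converge in total variation. So, after recentring, the function converges uniformly to its Poisson counterpart.

It follows that the bounds at $x$ and $x'$ converge jointly in law, with independent limits at the two points. The limits at $x$ enclose $V_s^x$. By Theorem 1, their expected difference tends to zero as $L\to\infty$. (If $g(x)=0$, both are zero.) Hence
$$
\big(V_{n,i}(x),V_{n,i}(x')\big)\to_w\big(V_s^x,V_s^{x'}\big),
$$
with independent components. By bounded convergence, the mean of $\int V_{n,i}^jf$ converges to the right side of (11), and its variance tends to zero. This proves (11).

Since $EV_s^x=\bar v(f(x),g(x))$, the bounded variables (10) converge in $L^1$, for each $s$, to
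$$
\int E\big[(V_s^x)^2\big]f(x)\,dx-\Big(\int f\,\bar v(f,g)\Big)^2 . \tag{12}
$$
The even steps are treated in the same way, with $u$ and $g$. Integrating over $s$ gives (9).

It remains to prove positivity. By Jensen's inequality, (12) is at least $\int\operatorname{Var}(V_s^x)f(x)\,dx$. The contribution of the even steps is nonnegative.

If $a,b>0$, then $v(0;G)$ is not constant. It is zero when $B_r$ contains no blue point. It is positive when the only point in $B_{2r}$ is a blue point of $B_r$. As $s\uparrow1$, $V_s\to v(0;G)$ in $L^2$, so $\int_0^1\operatorname{Var}(V_s)\,ds>0$. The set $\{fg>0\}$ has positive measure because $\delta<1$. Hence $\Sigma^2>0$. ∎

*Proof of Theorem 3.* Let
$$
\Gamma_n=\max_{0\le t\le2t_\alpha}\{tk-F_t(G_n)\},
$$
and let $\tilde t$ be the smallest maximizer. By (1) and (8),
$$
\mathbb P(\Gamma_n\ne kS_n)\le Ce^{-cn},\qquad E(\tilde t-t_\alpha)^2\to0 . \tag{13}
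$$
We show that $Z=\Gamma_n+F_{t_\alpha}(G_n)$ has variance $o(n)$.

Replace the $j$th of the $2n$ observations by an independent copy. Denote the resulting objects by $G_n'$, $\Gamma_n'$ and $Z_j'$. The function
$$\Delta(t)=F_t(G_n)-F_t(G_n')$$
is the difference between the values of the old and the new point in the same configuration. By Lemma 1(b), it is $1$-Lipschitz. Using $\tilde t$ as a trial value for $\Gamma_n'$, we find
$$
Z-Z_j'\le-\Delta(\tilde t)+\Delta(t_\alpha)\le|\tilde t-t_\alpha| .
$$
The Efron–Stein inequality [5, Theorem 3.1] gives
$$
\operatorname{Var}Z\le\sum_{j=1}^{2n}E(Z-Z_j')_+^2\le2n\,E(\tilde t-t_\alpha)^2=o(n).
$$

By Proposition 2, $n^{-1/2}(\Gamma_n-E\Gamma_n)\to_wN(0,\Sigma^2)$. Together with (13), this gives
$$
\sqrt n\,\big(S_n-E\Gamma_n/k\big)\to_wN(0,\sigma_\alpha^2).
$$
The limit has the unique median zero, so $m_n-E\Gamma_n/k=o(n^{-1/2})$. This proves the theorem with median centering, including the case of varying densities and levels.

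Finally, suppose that $P$ and $Q$ are fixed and have finite moments of order $2p$. We have
$$0\le\Gamma_n\le kS_n\le n^{p/d}\sum_i|X_i-Y_i|^p,$$
so $E(kS_n)^2$ grows at most polynomially. By (13) and the Cauchy–Schwarz inequality, $E(kS_n-\Gamma_n)\to0$. Thus $ES_n$ is also a valid centering. ∎
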